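\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cone}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title{A stability theorem for characteristic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

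\begin{document}
\maketitle

\begin{abstract}
Berkouk and Ginot showed that an interleaving between constructible sheaves on $\R$ produces a matching of their graded barcodes. Sheaves on $\R^n$ have no barcode, but the multiset of endpoints of the bars has a counterpart in every dimension: Kashiwara's characteristic cycle.

We prove that this cycle is stable in every dimension. If two compactly supported constructible sheaves are at convolution distance $\eps$, their cycles differ by $O(\eps)$ on smooth forms and by $O(\sqrt\eps)$ in flat norm, with constants linear in the microlocal mass. Both exponents are optimal. For complex constructible sheaves on $\C$ we obtain a bottleneck matching of vanishing cycles, with constant $1$.

As applications, we prove the optimal stability of the curvature measures of arbitrary compact subanalytic sets, and we show that the volume of exact Lagrangians in a cotangent bundle is lower semicontinuous for the spectral distance.
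\end{abstract}

\tableofcontents

\section{Introduction}

A topological descriptor is useful for noisy data only if it is stable. Curry \cite{Curry} and Kashiwara and Schapira \cite{KS18} proposed to describe a map $u:X\to\R^n$ by the sheaf $\mathrm Ru_*\kk_X$, and the latter proved that this sheaf depends on $u$ in a Lipschitz way for the convolution distance $d_C$. What remains is to extract from a sheaf some explicit geometric object that inherits this stability. This paper shows that the characteristic cycle is such an object, for every $n$.

\subsection*{Matchings on the real line}

A constructible sheaf on $\R$ is a sum of shifted constant sheaves on intervals. Berkouk and Ginot \cite{BG} proved that $d_C$ is a bottleneck distance between the resulting graded barcodes. Give each endpoint of a bar a co-orientation and a sign, according to the type and the degree of the bar. The endpoints then form a $0$-cycle in the cosphere bundle of $\R$, and the matching shows that the cycles of two sheaves at distance $\eps$ differ by at most a multiple of $\eps$ times the number of endpoints.

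This last statement makes sense in any dimension. A constructible sheaf $F$ on $\R^n$ has a Legendrian cycle $N(F)$ in $\R^n\times\mathbb S^{n-1}$, the trace of its characteristic cycle \cite{Kas85,KS90}. The number of endpoints becomes the \emph{mass} $\M(F)$, which is the volume of the microsupport in the cosphere bundle, weighted by the microlocal rank. When $F=\kk_X$, the cycle $N(F)$ is the normal cycle of $X$ and encodes all its curvature measures \cite{Fu94}.

\subsection*{Stability in higher dimension}

The known results for $n\geq2$ are largely negative. The interleaving distance of two-parameter modules, which is a convolution distance for a suitable norm \cite{BP21}, is NP-hard to compute \cite{BBK}, and decompositions into indecomposables are unstable (see the survey \cite{BBS}). Berkouk \cite{Ber} proved that a pseudo-distance on constructible functions which is controlled by $d_C$ cannot separate compactly supported functions with the same Euler integral. Hence no estimate of $N(F)-N(G)$ can involve $d_C(F,G)$ alone. On the positive side, one has the stability of projected barcodes \cite{BP24}, and that of signed Betti numbers for finitely presented multiparameter modules \cite{OS}.

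For subsets of $\R^n$, the stability of normal cycles has a longer history. Fu's uniqueness theorem \cite{Fu94} gives convergence statements under a mass bound, without a rate. Rates are known under regularity assumptions: for approximations of smooth hypersurfaces with control on the normals \cite{CM}, for offsets of sets of positive $\mu$-reach \cite{CCLT}, and for convex bodies \cite{HS}. In the last two cases the exponent is $1/2$. Cohen-Steiner and Edelsbrunner \cite{CE} had the idea of averaging the stability of barcodes over a family of test functions. It bounds global quantities, such as lengths or intrinsic volumes \cite{CC}. \c Cineli, Ginzburg and G\"urel \cite{CGG} use a similar averaging in Floer theory. We start from the same idea.

\subsection*{Content of the paper}

Our main result, Theorem~\ref{T:main}, is the inequality
\[
|N(F)(\varphi)-N(G)(\varphi)|\leq C_n\big(\M(F)+\M(G)\big)\min\Big\{\eps\,\|\varphi\|_{C^3},\ \sqrt\eps\,\big(\|\varphi\|_\infty+\|d\varphi\|_\infty\big)\Big\}.
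\]
Here $F$ and $G$ are any two compactly supported constructible sheaves on $\R^n$, $\eps=d_C(F,G)$, and $\varphi$ is any smooth $(n-1)$-form. The constant depends only on $n$. The factor given by the mass is what removes the obstruction of \cite{Ber}. This is a stability theorem and not an isometry theorem: there is no reverse inequality, since $N(F)$ does not see the monodromy of a local system.

Averages over global test functions are not sufficient for this, because they do not produce a given test form with controlled weights. We use instead the barcodes of small lenses, whose endpoints come from a small region of phase space, and we decompose test forms into lenses at all scales. The paper is organized as follows.

\begin{enumerate}
\item Section 2 recalls the convolution distance and the characteristic cycle.
\item Section 3 attaches a graded barcode to a sheaf and a lens, and computes the average of its Euler characteristic in terms of $N(F)$.
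\item Section 4 shows that an interleaving of sheaves induces matchings between these barcodes.
\item Section 5 proves the stability theorem.
\item Section 6 treats complex constructible sheaves, for which no cancellation occurs. On $\C$ their vanishing cycles satisfy a bottleneck stability theorem with constant $1$ (Theorem~\ref{T:complex}), although the category is of wild representation type.
\item Section 7 shows that the exponents are optimal, and gives applications to curvature measures, to limits of sheaves and to Lagrangian submanifolds. In particular we obtain, in cotangent bundles of oriented manifolds and for every Riemannian metric, the semicontinuity of Lagrangian volume that was established in \cite{CGG} for tori and for certain K\"ahler metrics.
\end{enumerate}

\section{Preliminaries}

\subsection{Notations and metric for sheaves}

We fix a field $\kk$ and follow the notations of \cite{KS90}. A sheaf is an object of $\D^b(\kk_X)$, and constructible means $\R$-constructible. On $\R^n$, the convolution is $F\star G=\mathrm Rs_!(F\boxtimes G)$, where $s$ is the addition. If $A$ and $A'$ are closed convex sets and $s$ is proper on $A\times A'$, then $\kk_A\star\kk_{A'}\simeq\kk_{A+A'}$, compatibly with restriction morphisms.

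Let $B_\eps$ be the closed Euclidean ball of radius $\eps$ and $\K_\eps=\kk_{B_\eps}$. The restriction $\K_\eps\to\K_0$ induces the smoothing morphism $F\star\K_\eps\to F$. An \emph{$\eps$-interleaving} is a pair of morphisms $F\star\K_\eps\to G$ and $G\star\K_\eps\to F$ whose two composites $F\star\K_{2\eps}\to F$ and $G\star\K_{2\eps}\to G$ are the smoothing morphisms. The distance $d_C(F,G)$ is the infimum of such $\eps$. We use two known results.

\begin{thm}[\cite{KS18}]\label{T:KS}
If $X$ is locally compact, $F\in\D^b(\kk_X)$ and $u,u':X\to\R^n$ are continuous, then $d_C(\mathrm Ru_*F,\mathrm Ru'_*F)\leq\sup|u-u'|$.
\end{thm}

\begin{thm}[\cite{BG}]\label{T:BG}
Let $V$ and $V'$ be finite direct sums of sheaves $\kk_{[a,a')}[-i]$ on $\R$, with bounded bars. If they are $\eps$-interleaved, there is in each degree a partial bijection between their bars such that the endpoints of matched bars differ by at most $\eps$, and unmatched bars have length at most $2\eps$.
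\end{thm}

\subsection{Characteristic cycle and mass}

Let $F$ be constructible on an oriented analytic manifold $X$ of dimension $n=m+1\geq2$. The microsupport of $F$ defines a closed subanalytic Legendrian set $\Lambda_F$ in the cosphere bundle $S^*X$. For a smooth function $u$ with $du(x)\neq0$, the \emph{Morse group} is
\[
\Phi_u(x)=\big(\RG_{\{u\geq u(x)\}}F\big)_x .
\]
It vanishes unless the class $\lambda$ of $du(x)$ lies in $\Lambda_F$.

There is an analytic submanifold $\Lambda_F^\circ$, open in $\Lambda_F$ and with complement of dimension less than $m$, with the following property. Call $\lambda$ a \emph{nondegenerate} critical point of $u$ if the graph of $du$ meets the cone over $\Lambda^\circ_F$ transversally at $du(x)$. At such a point:
\begin{itemize}
\item the total dimension $r_F(\lambda)$ of $\Phi_u(x)$ is finite and independent of $u$, and $\Phi_u(x)$ depends only on the $2$-jet of $u$ \cite[Proposition 7.5.3]{KS90};
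\item the Euler characteristic $\chi(\Phi_u(x))$ is the local intersection number of the graph of $du$ with the characteristic cycle of $F$ \cite[Section 9.5]{KS90}.
\end{itemize}
We write $N(F)$ for the cycle induced by the characteristic cycle on $S^*X$. It is an $m$-dimensional current without boundary, given by integration on $\Lambda_F^\circ$ with integer multiplicities of absolute value at most $r_F$.

\begin{defi}
Given a metric on $S^*X$, the \emph{mass} of $F$ in a Borel set $U$ is
\[
\M(F;U)=\int_{\Lambda_F^\circ\cap U}r_F\,d\mathcal H^m .
\]
For $X=\R^n$ we use the product metric on $\R^n\times\mathbb S^{n-1}$ and put $\M(F)=\M(F;S^*X)$.
\end{defi}

The mass is finite when $F$ has compact support. The flat norm of a current $T$ is $\mathbf F(T)=\sup\{T(\varphi):\|\varphi\|_\infty\leq1,\ \|d\varphi\|_\infty\leq1\}$.

\subsection{Local coordinates}

Write $X=\R^m\times\R$ with coordinates $(y,z)$, and let $e=(0,1)$. The covectors $dz-p\cdot dy$ identify $J=\R^{2m+1}$, with coordinates $(y,z,p)$, with an open subset of $S^*X$. Its contact form is $\alpha=dz-p\cdot dy$. In local statements $J$ has its Euclidean metric. For a smooth function $f$ on $\R^m$ we put
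\[
\bv_f=p-\nabla f(y),\qquad \bt_f=z-f(y)-\bv_f\cdot y,\qquad \omega_f=\bv_f^*(dv_1\wedge\dots\wedge dv_m).
\]
For $v\in\R^m$, the critical points of the function $u=z-f(y)-v\cdot y$ are the points $\lambda\in\Lambda_F\cap J$ with $\bv_f(\lambda)=v$. The critical value is $\bt_f(\lambda)$. Such a point is nondegenerate when $\bv_f|_{\Lambda_F^\circ}$ is a local diffeomorphism at $\lambda$. We then write $\chi_f(\lambda)$ for the Euler characteristic of its Morse group.

By Sard's theorem, for almost every $v$ all critical points are nondegenerate. We fix the overall sign of $N(F)$ so that $\chi_f(\lambda)$ is the local degree of $\bv_f$ on $N(F)$. The area formula then gives
\begin{align}
N(F)(\zeta\,\omega_f)&=\int_{\R^m}\sum_{\bv_f(\lambda)=v}\zeta(\lambda)\chi_f(\lambda)\,dv,\label{E:index}\\
\int_{\R^m}\sum_{\lambda\in U,\ \bv_f(\lambda)=v}r_F(\lambda)\,dv&\leq\sup_U\|d\bv_f\|^m\ \M(F;U),\label{E:count}
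\end{align}
for $\zeta$ a bounded Borel function whose support meets $\Lambda_F$ in a bounded set.

We say that $F$ is \emph{vertically bounded} if, over each bounded open set of $y$, it is locally constant for $|z|$ large. Compactly supported sheaves are vertically bounded.

\section{Computations with lenses}

In this section $F$ is constructible and vertically bounded on $\R^m\times\R$. We fix smooth functions $f$ and $b$ on $\R^m$, with $b\geq0$ compactly supported.

\subsection{The barcode of a lens}

\begin{defi}
For $v\in\R^m$, the \emph{lens} of $(f,b,v)$ is the set
\[
\Sigma=\{(y,z):\ 0<z-f(y)-v\cdot y\leq b(y)\}.
\]
We let $V_v(F)$ be the restriction of $F\star\kk_{-\Sigma}$ to the line $\R e\simeq\R$. Its stalk at $t$ is $\RG_c(\Sigma+te;F)$.
\end{defi}

Lenses are used in \cite{GV} to characterize microsupports. The point for us is that $V_v(F)$ only involves the part of $\Lambda_F$ lying over $\supp b$.

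\begin{prop}\label{P:barcode}
Assume that the points of $\Lambda_F$ over $\supp b$ where $\bv_f=v$ or $\bv_{f+b}=v$ are nondegenerate. Then $V_v(F)$ is a finite direct sum of sheaves $\kk_{[a,a')}[-i]$ with bounded bars. The number of endpoints located at $c$ is at most
\[
\sum_{(\bv_{f+b},\bt_{f+b})(\lambda)=(v,c)}r_F(\lambda)+\sum_{(\bv_f,\bt_f)(\lambda)=(v,c)}r_F(\lambda),
\]
and
\[
\chi\big(V_v(F)_t\big)=\sum_{\bv_{f+b}(\lambda)=v,\ \bt_{f+b}(\lambda)\leq t}\chi_{f+b}(\lambda)-\sum_{\bv_f(\lambda)=v,\ \bt_f(\lambda)\leq t}\chi_f(\lambda).
\]
All the sums are taken over points above $\supp b$.
\end{prop}

\begin{proof}
The critical points above $\supp b$ are isolated and form a compact set, so they are finite in number. Put $u_0=z-f-v\cdot y$ and $u_1=u_0-b$. On $X\times\R$, let $\mathcal F_j=(F\boxtimes\kk_\R)_{\{u_j\leq t\}}$, and let $\mathcal F$ be the fiber of the restriction $\mathcal F_1\to\mathcal F_0$. The support of $\mathcal F$ lies over $\supp b$ and is proper over $\R$. The direct image of $\mathcal F$ on $\R$ is $V=V_v(F)$.

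The set $\{u_j\leq t\}$ is fibered in intervals over $X$. Therefore the stalk of $\RG_{\{t\leq c\}}\mathcal F_j$ at $(x,c)$ is zero, and the stalk of $\RG_{\{t\geq c\}}\mathcal F_j$ is $\Phi_{u_j}(x)$ if $u_j(x)=c$ and zero otherwise. By proper base change, $(\RG_{\{t\leq c\}}V)_c=0$ for every $c$. Likewise $(\RG_{\{t\geq c\}}V)_c$ is the direct sum, over the points $x$ above $\supp b$, of the fibers of a morphism from the stalk just computed for $j=1$ to the one for $j=0$.

Hence $V$ is locally constant outside the critical values, with finite-dimensional jumps. For $|t|$ large, $F$ is locally constant near $\Sigma+te$, which is fibered in half-open intervals, so $V_t=0$. Thus $V$ is constructible with compact support, and its bars have the form $[a,a')$ because $(\RG_{\{t\leq c\}}V)_c=0$. For such a sheaf, the dimension of $(\RG_{\{t\geq c\}}V)_c$ is the number of endpoints at $c$, and its Euler characteristic is the jump of $\chi(V_t)$ at $c$.
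\end{proof}

\subsection{A Crofton formula}

Let $w$ be a smooth compactly supported function on $\R^m\times\R$. We define compactly supported $m$-forms on $J$ by
\begin{equation}\label{E:eta}
\eta_s=b(y)\;w(\bv_{f+sb},\bt_{f+sb})\;\omega_{f+sb}.
\end{equation}

\begin{prop}\label{P:crofton}
One has $\displaystyle\iint w(v,t)\,\chi\big(V_v(F)_t\big)\,dv\,dt=N(F)\Big(\int_0^1\eta_s\,ds\Big)$.
\end{prop}

\begin{proof}
Let $W(v,c)=\int_c^\infty w(v,t)\,dt$ and $\beta_s=W(\bv_{f+sb},\bt_{f+sb})\,\omega_{f+sb}$. The forms $\beta_s$ all coincide away from $\supp b$. By Proposition~\ref{P:barcode} and \eqref{E:index}, the left-hand side equals $N(F)(\beta_1-\beta_0)$.

We have $\beta_s=\Theta_s^*\beta$, where
\[
\beta=W(p,z-p\cdot y)\,dp,\qquad\Theta_s(y,z,p)=(y,\ z-f-sb,\ p-\nabla f-s\nabla b),
\]
and $dp=dp_1\wedge\dots\wedge dp_m$. The maps $\Theta_s$ preserve $\alpha$ and are generated by the vector field $Z=-b\,\partial_z-\nabla b\cdot\partial_p$. Since $d\beta=-w(p,z-p\cdot y)\,\alpha\wedge dp$ and $\alpha(Z)=-b$, Cartan's formula gives
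\[
\partial_s\beta_s=\eta_s+\alpha\wedge(\cdots)+d\,\Theta_s^*(\iota_Z\beta).
\]
The current $N(F)$ vanishes on the second term because it is Legendrian. It vanishes on the third because it is a cycle and the support of $\Theta_s^*(\iota_Z\beta)$ meets $\Lambda_F$ in a compact set. It remains to integrate in $s$.
\end{proof}

\section{Structure of $\eps$-interleavings}

\subsection{Vertical interleavings}

For $\mu>0$ let $\cone_\mu=\{z\geq\mu|y|\}$, and let $\cone_\infty=[0,\infty)e$.

\begin{defi}
Two sheaves on $\R^m\times\R$ are \emph{$(\mu,\eps)$-interleaved} if, with $\cone=\cone_\mu$, there are morphisms
\[
F\star\kk_{\cone-\eps e}\to G\star\kk_\cone,\qquad G\star\kk_{\cone-\eps e}\to F\star\kk_\cone
\]
such that each of them, composed with the translate of the other by $-\eps e$, is induced by the restriction $\kk_{\cone-2\eps e}\to\kk_\cone$.
\end{defi}

The case $\mu=\infty$ is the notion of interleaving used in Tamarkin's category. It implies the others, by convolution with $\kk_{\cone_\mu}$.

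\begin{lem}\label{L:vertical}
If $F$ and $G$ are $\eps$-interleaved, they are $(\mu,\delta)$-interleaved for $\delta=\eps\sqrt{1+\mu^2}$.
\end{lem}

\begin{proof}
We have $\cone+B_\eps\subset\cone-\delta e$. This gives a morphism
\[
F\star\kk_{\cone-\delta e}\to F\star\kk_{\cone+B_\eps}\simeq(F\star\K_\eps)\star\kk_\cone\to G\star\kk_\cone,
\]
and a similar one in the other direction. Convolution is a bifunctor, so their composite is the restriction from $\cone-2\delta e$ to $\cone+B_{2\eps}$ followed by the smoothing morphism. This is the restriction to $\cone$.
\end{proof}

\subsection{Matching the barcodes of lenses}

Let $F$ and $G$ be constructible, vertically bounded and $(\mu,\eps)$-interleaved, with $\mu<\infty$. We keep $f$, $b$, $w$ as in Section 3, and assume that for some ball $D\supset\supp b$,
\begin{equation}\label{E:slope}
\sup_D|\nabla f|+\sup|\nabla b|+|v|<\mu\qquad\text{for all }(v,t)\in\supp w .
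\end{equation}

\begin{lem}\label{L:lensinter}
For $v$ as in \eqref{E:slope}, the sheaves $V_v(F)$ and $V_v(G)$ are $\eps$-interleaved.
\end{lem}

\begin{proof}
Changing $f$ outside $D$ does not change $\Sigma$. We can thus write $-\Sigma=E_1\setminus E_0$, where $E_0\subset E_1$ are the epigraphs of two functions with Lipschitz constant less than $\mu$. The set $E_j\cap(x-\cone)$ is empty if $x\notin E_j$, and is compact and star-shaped if $x\in E_j$. Hence $\kk_\cone\to\kk_{\{0\}}$ induces isomorphisms $\kk_\cone\star\kk_{E_j}\simeq\kk_{E_j}$, and so $\kk_\cone\star\kk_{-\Sigma}\simeq\kk_{-\Sigma}$. It follows that $V_v(F\star\kk_\cone)\simeq V_v(F)$.

The functor $V_v$ commutes with convolution by sheaves supported on $\R e$, and $\kk_{\cone-\eps e}\simeq\kk_\cone\star\kk_{[-\eps,\eps]e}$. So $V_v$ sends $F\star\kk_{\cone-\eps e}$ to $V_v(F)\star\K_\eps$, and sends restrictions to smoothing morphisms. We apply it to the given interleaving.
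\end{proof}

\begin{prop}\label{P:lens}
Let $U\subset J$ be the set of points above $\supp b$ at which $(\bv_f,\bt_f)$ or $(\bv_{f+b},\bt_{f+b})$ is within $\eps$ of $\supp w$. If $\|d\bv_f\|\leq H$ and $\|d\bv_{f+b}\|\leq H$ on $U$, then
\[
\Big|\big(N(F)-N(G)\big)\Big(\int_0^1\eta_s\,ds\Big)\Big|\leq4H^m\,\eps\,\|w\|_\infty\big(\M(F;U)+\M(G;U)\big).
\]
\end{prop}

\begin{proof}
For almost every $v$ in the projection of $\supp w$, Proposition~\ref{P:barcode} and Lemma~\ref{L:lensinter} allow us to apply Theorem~\ref{T:BG}. An unmatched bar containing $t$ has an endpoint in $[t-\eps,t+\eps]$. So does a matched bar containing $t$ whose partner does not contain $t$. Therefore $|\chi(V_v(F)_t)-\chi(V_v(G)_t)|$ is at most the number of endpoints of the two barcodes in $[t-\eps,t+\eps]$.

Multiply by $|w(v,t)|$ and integrate in $t$. Each endpoint contributes at most $2\eps\|w\|_\infty$, and contributes nothing unless it comes from a critical point in $U$. Now integrate in $v$, using the count of endpoints in Proposition~\ref{P:barcode} and the inequality \eqref{E:count} for $f$ and for $f+b$. Proposition~\ref{P:crofton} concludes.
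\end{proof}

\section{Stability theorem}

We fix $R\geq1$ and write $Q_r=[-r,r]^{2m+1}\subset J$. Until Theorem~\ref{T:local}, a constant is a number depending only on $m$ and $R$, and $C$ denotes various constants. Two constants $\mu$ and $R'$ will be chosen in Lemma~\ref{L:step}. We consider vertically bounded constructible sheaves $F$ and $G$ which are $(\mu,\eps)$-interleaved, with $\eps\leq1$, and we put
\[
T=N(F)-N(G),\qquad\M=\M(F;Q_{R'})+\M(G;Q_{R'}).
\]
The regularity of a function or a form at scale $\rho\leq1$ is measured by
\[
\|\varphi\|_{l,\rho}=\max_{0\leq i\leq l}\rho^i\|\nabla^i\varphi\|_\infty .
\]
We set $q=m+10$.

\subsection{Decomposition of test forms}

\begin{lem}\label{L:span}
There are finitely many quadratic forms $f_i$ on $\R^m$ such that every $m$-form $\varphi$ on $J$ agrees on Legendrian $m$-planes with a sum $\sum a_i\,\omega_{f_i}$. The $a_i$ are fixed linear combinations of the coefficients of $\varphi$, with coefficients polynomial in $p$.
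\end{lem}

\begin{proof}
On a Legendrian plane $dz=p\cdot dy$, and the projection of this plane to the coordinates $(y,p)$ is Lagrangian. Let $P\subset\bigwedge^m\R^{2m}$ be the span of the $m$-vectors of Lagrangian planes. It is enough to show that the $\omega_f$, for $f$ quadratic, span $P^*$.

Up to a scalar, $\omega_f$ is the wedge product with the $m$-vector of the graph of $\nabla f$. These graphs are dense among Lagrangian planes, so their $m$-vectors span $P$. It remains to see that the wedge pairing on $P$ is nondegenerate. The standard complex structure $I$ preserves $P$. On Lagrangian $m$-vectors it agrees with the Hodge star, up to a sign depending only on $m$. Hence $\xi\wedge I\xi=\pm|\xi|^2\,\mathrm{vol}$ for all $\xi\in P$.
\end{proof}

We fix a smooth function $\kappa$ on $J$, supported in the unit ball, with integral one and vanishing moments of orders one and two. Let $\kappa_\rho=\rho^{-2m-1}\kappa(\cdot/\rho)$.

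\begin{lem}\label{L:dyadic}
Let $\varphi$ be a compactly supported form of class $C^3$, and $\rho_j=2^{-j}\rho$. Then $\varphi=\sum_{j\geq1}\varphi_j$, where $\varphi_j$ is smooth, is supported within $\rho$ of $\supp\varphi$, and satisfies $\|\varphi_j\|_{q,\rho_j}\leq C\,8^{-j}\|\varphi\|_{3,\rho}$.
\end{lem}

\begin{proof}
Take $\varphi_1=\kappa_{\rho_1}*\varphi$ and $\varphi_j=(\kappa_{\rho_j}-\kappa_{\rho_{j-1}})*\varphi$ for $j\geq2$. The latter kernels and their derivatives annihilate polynomials of degree two, so the bound follows from Taylor's formula.
\end{proof}

\subsection{The estimate at a fixed scale}

We first show that a test form is an average of lenses, up to a small error. The error is then absorbed.

\begin{lem}\label{L:step}
There are constants $\mu$, $R'$, $C_0$, $C_1$ with the following property. Let $0<\rho,\sigma\leq1$, and let $\varphi$ be a smooth $m$-form supported in $Q_{R+2}$ with $\|\varphi\|_{q,\rho}\leq1$. Then there is a form $\varphi'$, supported within $C_0\rho$ of $\supp\varphi$, such that
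\[
\|\varphi'\|_{3,\rho}\leq C_1\sigma,\qquad|T(\varphi)-T(\varphi')|\leq C_1\frac{\eps\,\M}{\sigma\rho^2}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{L:span} we may assume $\varphi=a\,\omega_f$, where $f$ is one of the $f_i$ and $\|a\|_{q,\rho}\leq C$. We view $a$ as a function of $(y,v,t)=(y,\bv_f,\bt_f)$. This is a polynomial change of coordinates with polynomial inverse, so the bound on $a$ is preserved up to a constant.

\emph{Separation of variables.} For $j\in\Z^m$ let $D_j=\rho j+[-2\rho,2\rho]^m$. We claim that
\[
a=\sum_j\sum_\nu b_{j\nu}(y)\,w_{j\nu}(v,t),
\]
where the functions on the right are smooth and satisfy:
\begin{itemize}
\item $b_{j\nu}\geq0$, $\ \supp b_{j\nu}\subset D_j$ and $\|b_{j\nu}\|_{5,\rho}\leq1$;
\item $\sum_\nu\|w_{j\nu}\|_{4,\rho}\leq C$ for each $j$;
\item $\supp w_{j\nu}$ lies in the projection of $\supp a\cap\{y\in D_j\}$.
\end{itemize}
To see this, take a partition of unity $\theta(y/\rho-j)$ with $\theta$ supported in $(-1,1)^m$. Expand $\theta(y/\rho-j)\,a$ as a real Fourier series in $y$ on $D_j$. The coefficient of frequency $\nu\in\Z^m$ is a function of $(v,t)$ whose norm $\|\cdot\|_{4,\rho}$ is at most $C(1+|\nu|)^{-m-6}$. Multiply the series by $\tilde\theta(y/\rho-j)$, where $\tilde\theta\geq0$ equals one on $\supp\theta$ and is supported in $(-2,2)^m$. The product of this cut-off with a sine or a cosine of frequency $\nu$ is a difference of two nonnegative functions whose norms $\|\cdot\|_{5,\rho}$ are at most $C(1+|\nu|)^5$. After normalizing these functions and reindexing, the claim follows from the convergence of $\sum(1+|\nu|)^{-m-1}$.

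\emph{One term.} Let $(b,w)=(b_{j\nu},w_{j\nu})$ and $h=\sigma\rho^2$. Define $\eta_s$ by \eqref{E:eta}, and put $\bar\eta=h^{-1}\int_0^h\eta_s\,ds$. Note that $\eta_0=b\,w\,\omega_f$.

We apply Proposition~\ref{P:lens} to $(f,hb,w)$. The gradient and the Hessian of $hb$ are bounded by constants, and so are $y$ on $\supp b$ and $(v,t)$ on $\supp w$. Hence \eqref{E:slope} holds for a constant $\mu$, the number $H$ is a constant, and $U\subset Q_{R'}$ for a constant $R'$. We obtain
\begin{equation}\label{E:oneterm}
|T(\bar\eta)|\leq C\,\frac{\eps}{\sigma\rho^2}\,\|w\|_\infty\big(\M(F;U_j)+\M(G;U_j)\big),\qquad U_j=Q_{R'}\cap\{y\in D_j\}.
\end{equation}
For $0\leq s\leq h$ we have
\[
\bv_{f+sb}-\bv_f=-s\nabla b,\qquad\bt_{f+sb}-\bt_f=s(\nabla b\cdot y-b).
\]
Both have norm $\|\cdot\|_{3,\rho}$ at most $C\sigma\rho$. The coefficients of $\omega_{f+sb}-\omega_f$ are polynomials without constant term in $s\nabla^2b$, so they have norm $\|\cdot\|_{3,\rho}$ at most $C\sigma$. The chain rule and the mean value theorem give
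\begin{equation}\label{E:error}
\|\eta_0-\bar\eta\|_{3,\rho}\leq C\sigma\|w\|_{4,\rho}.
\end{equation}
The same formulas show that $\eta_s$ is supported within $C\rho$ of $\supp a$.

\emph{Summation.} Let $\varphi'$ be the sum of the forms $\eta_0-\bar\eta$ over all $(j,\nu)$. The cubes $D_j$ have bounded overlap, so \eqref{E:error} gives the bound on $\varphi'$. The difference $\varphi-\varphi'$ is the sum of the forms $\bar\eta$, so \eqref{E:oneterm} gives the bound on $T(\varphi)-T(\varphi')$. We enlarge $R'$ so that $R'\geq R+3+C_0$.
\end{proof}

\begin{prop}\label{P:scale}
There is a constant $\rho_0\in(0,1]$ such that, for $\rho\leq\rho_0$ and every smooth $m$-form $\varphi$ supported in $Q_{R+1}$,
\[
|T(\varphi)|\leq C\,\frac{\eps}{\rho^2}\,\M\,\|\varphi\|_{q,\rho}.
\]
\end{prop}

\begin{proof}
Put $C_2=2C_0+2$ and $\rho_0=1/C_2$. Let $\mathcal A(\rho)$ be the set of smooth forms supported in $Q_{R+2-C_2\rho}$ with $\|\varphi\|_{q,\rho}\leq1$, and let
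\[
A=\sup\big\{\rho^2|T(\varphi)|:\ \rho\leq\rho_0,\ \varphi\in\mathcal A(\rho)\big\}.
\]
This number is finite, since $|T(\varphi)|\leq C\M\|\varphi\|_\infty$. We must prove $A\leq C\eps\M$.

Given $\varphi\in\mathcal A(\rho)$, take $\varphi'$ from Lemma~\ref{L:step} and decompose it by Lemma~\ref{L:dyadic}. The pieces $\varphi'_j$ are supported in $Q_r$ with
\[
r=R+2-C_2\rho+(C_0+1)\rho=R+2-C_2\rho/2 .
\]
Hence $\varphi'_j\in C\sigma8^{-j}\mathcal A(2^{-j}\rho)$ for all $j\geq1$, and
\[
|T(\varphi')|\leq\sum_{j\geq1}C\sigma\,8^{-j}\,4^j\rho^{-2}A\leq C_3\,\sigma\rho^{-2}A,
\]
with a constant $C_3\geq1$. Therefore $A\leq C_1\eps\M/\sigma+C_3\sigma A$. We conclude by taking $\sigma=1/(2C_3)$.
\end{proof}

\subsection{Stability theorem}

\begin{thm}[Local stability]\label{T:local}
For all $m\geq1$ and $R\geq1$ there are $\mu$, $R'$ and $C$ with the following property. Let $F$ and $G$ be vertically bounded constructible sheaves on $\R^m\times\R$ which are $(\mu,\eps)$-interleaved, and let $\M=\M(F;Q_{R'})+\M(G;Q_{R'})$. For every smooth $m$-form $\varphi$ supported in $Q_R$,
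\[
|N(F)(\varphi)-N(G)(\varphi)|\leq C\,\M\,\min\Big\{\eps\|\varphi\|_{C^3},\ \sqrt\eps\big(\|\varphi\|_\infty+\|d\varphi\|_\infty\big)\Big\}.
\]
\end{thm}

\begin{proof}
The case $\eps>1$ follows from $|T(\varphi)|\leq C\M\|\varphi\|_\infty$, so let $\eps\leq1$. Put $\rho_j=2^{-j}\rho_0$. Lemma~\ref{L:dyadic} and Proposition~\ref{P:scale} give
\[
|T(\varphi)|\leq C\eps\M\sum_{j\geq1}8^{-j}4^j\,\|\varphi\|_{C^3},
\]
which is the first bound.

For the second, note that $\kappa_1-\kappa_2$ has integral zero. It is therefore the divergence of a smooth vector field $Y=(Y^l)$ supported in the ball of radius $2$. Write $Y^l_\rho=\rho^{-2m-1}Y^l(\cdot/\rho)$. By Cartan's formula,
\[
(\kappa_{\rho_j}-\kappa_{\rho_{j-1}})*\varphi=\rho_j\sum_l\partial_l\big(Y^l_{\rho_j}*\varphi\big)=\psi_j+\text{an exact form},
\]
where $\psi_j=\rho_j\sum_l\iota_{\partial_l}(Y^l_{\rho_j}*d\varphi)$ and the exact form has a compactly supported primitive. Since $T$ is a cycle,
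\[
T(\varphi)=T(\kappa_{\rho_0}*\varphi)+\sum_{j\geq1}T(\psi_j).
\]
These forms are supported in $Q_{R+1}$, and $\|\psi_j\|_{q,\rho_j}\leq C\rho_j\|d\varphi\|_\infty$. By Proposition~\ref{P:scale}, the first term is at most $C\eps\M\|\varphi\|_\infty$. By the same proposition and the trivial bound,
\[
|T(\psi_j)|\leq C\M\,\|d\varphi\|_\infty\min\{\rho_j,\ \eps/\rho_j\}.
\]
Splitting the sum at $\rho_j=\sqrt\eps$ gives two geometric series, each bounded by $2\sqrt\eps$.
\end{proof}

\begin{thm}[Stability]\label{T:main}
For each $n\geq2$ there is a constant $C_n$ such that the following holds. Let $F,G\in\D^b_{\R c}(\kk_{\R^n})$ have compact support, and let $\eps=d_C(F,G)$ be finite. For every smooth $(n-1)$-form $\varphi$ on $\R^n\times\mathbb S^{n-1}$,
\[
|N(F)(\varphi)-N(G)(\varphi)|\leq C_n\,\eps\,\big(\M(F)+\M(G)\big)\,\|\varphi\|_{C^3}.
\]
Moreover,
\[
\mathbf F\big(N(F)-N(G)\big)\leq C_n\sqrt\eps\,\big(\M(F)+\M(G)\big).
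\]
\end{thm}

\begin{proof}
Choose a partition of unity on $\R^n\times\mathbb S^{n-1}$ which is invariant under $\Z^n$, each member being supported in the product of a unit cube with a cap $\{\pm\xi_i>1/(2\sqrt n)\}$. Multiplication by a member increases $\|\varphi\|_{C^3}$ and $\|\varphi\|_\infty+\|d\varphi\|_\infty$ by at most a constant factor. An isometry of $\R^n$ takes its support into $Q_R$, for some $R$ depending only on $n$.

For $\eps'>\eps$, Lemma~\ref{L:vertical} gives a $(\mu,\eps'\sqrt{1+\mu^2})$-interleaving in each of these coordinate systems, and Theorem~\ref{T:local} applies. The corresponding copies of $Q_{R'}$ have bounded overlap, and on each of them the metric of $J$ is comparable to that of $\R^n\times\mathbb S^{n-1}$. We sum the estimates and let $\eps'$ tend to $\eps$.
\end{proof}

\section{Bottleneck matching in the complex case}

The mass appears in Theorem~\ref{T:main} because nearby sheets of the microsupport can cancel. For complex constructible sheaves on $\C$ they cannot, and one recovers a matching in the sense of \cite{BG}.

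\subsection{Sheaves with isolated singularities}

Let $n\geq2$, and let $F$ be a constructible sheaf on $\R^n$ which is locally constant outside a finite set $S$. For $n=2$ these are exactly the algebraically constructible complexes on $\C$, and they include the perverse sheaves. For $c\in S$, let $\Phi_c(F)$ be the fiber of the morphism from $F_c$ to a nearby stalk. Its isomorphism class does not depend on the nearby point, because $\mathbb S^{n-1}$ is connected. For $n=2$ it is the complex of vanishing cycles, up to the usual shift.

\begin{defi}
The multiset $\B^i(F)$ contains each $c\in S$ with multiplicity $\dim H^i\Phi_c(F)$.
\end{defi}

Fix a unit vector $e$ which is not parallel to the difference of two distinct points of $S$. Let $I_c=c+[0,\infty)e$, so that $\RG_c(I_c;F)\simeq\Phi_c(F)$.

\begin{lem}\label{L:rays}
Let $Z=D+[0,\infty)e$, where $D$ is a closed ball or a point. Restriction induces an isomorphism
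\[
\RG_c(Z;F)\simeq\bigoplus_{c\in S\cap Z}\RG_c(I_c;F).
\]
\end{lem}

\begin{proof}
The rays $I_c$ are disjoint. A line parallel to $e$ meets $Z\setminus\bigcup_{c\in S\cap Z}I_c$ in the empty set, or in a half-open interval on which $F$ is constant. By base change along the projection parallel to $e$, this complement has no compactly supported cohomology.
\end{proof}

\subsection{Induced matching}

The next proof uses the triangularization argument of Bjerkevik \cite{Bje}, as does \cite{BG}. Here the order is the height in the direction of the rays.

\begin{thm}[Matching of vanishing cycles]\label{T:complex}
Let $n\geq2$, and let $F$ and $G$ be constructible sheaves on $\R^n$ which are locally constant outside a finite set. For each $i\in\Z$, there is a bijection $\B^i(F)\to\B^i(G)$ that moves every point by at most $d_C(F,G)$, provided this distance is finite.
\end{thm}

\begin{proof}
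There are finitely many bijections, so it is enough to start from an $\eps$-interleaving and find one that moves points by at most $\eps$. Take a common set $S$ for $F$ and $G$, and put $E_c(F)=H^i_c(I_c;F)$. For $P\subset S$ let $E_P(F)=\bigoplus_{c\in P}E_c(F)$.

For $Z$ as in Lemma~\ref{L:rays}, one has $\RG_c(Z;F\star\K_\eps)\simeq\RG_c(Z+B_\eps;F)$, and the smoothing morphism corresponds to restriction. Taking $Z\supset S$, we see that the interleaving induces mutually inverse maps
\[
A:E_S(F)\to E_S(G),\qquad A':E_S(G)\to E_S(F).
\]
The component of $A$ with values in $E_{c'}(G)$ factors through the restriction to $H^i_c(I_{c'}+B_\eps;F)$. By Lemma~\ref{L:rays}, the block $A_{c'c}$ therefore vanishes unless $c\in I_{c'}+B_\eps$. In particular,
\begin{equation}\label{E:height}
A_{c'c}\neq0\ \text{ and }\ |c-c'|>\eps\quad\Longrightarrow\quad c\cdot e>c'\cdot e .
\end{equation}
The same holds for $A'$.

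Let $P\subset S$, and let $P'$ be the set of points of $S$ within $\eps$ of $P$. For $c,d\in P$, the $(d,c)$ block of the identity of $E_P(F)$ is $\sum_{c'\in S}A'_{dc'}A_{c'c}$. If $c'\notin P'$ and the corresponding term is nonzero, then \eqref{E:height} gives $c\cdot e>c'\cdot e>d\cdot e$. The terms with $c'\notin P'$ thus add up to a nilpotent endomorphism. Consequently the composite
\[
E_P(F)\to E_{P'}(G)\to E_P(F)
\]
is invertible, and $\dim E_P(F)\leq\dim E_{P'}(G)$. Hall's marriage theorem gives an injection $\B^i(F)\to\B^i(G)$ that moves points by at most $\eps$. It is a bijection because $A$ is an isomorphism.
\end{proof}

\begin{cor}
Let $F$ and $G$ be algebraically constructible complexes on $\C^n$ at finite distance, and let $\ell$ be a complex linear form of norm one. For each $i$, the multisets $\B^i(\mathrm R\ell_!F)$ and $\B^i(\mathrm R\ell_!G)$ can be matched within $d_C(F,G)$.
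\end{cor}

\begin{proof}
The direct images are algebraically constructible on $\C$. The functor $\mathrm R\ell_!$ commutes with convolution and sends $\K_\eps$ to $\K_\eps$, so it preserves $\eps$-interleavings.
\end{proof}

The inequality of Theorem~\ref{T:complex} is an equality along small isomonodromic deformations.

\begin{cor}[Local isometry]
Let $F$ be as in Theorem~\ref{T:complex}, and assume that $\Phi_c(F)\neq0$ for all $c\in S$. Let $(a_c)_{c\in S}$ be vectors shorter than half the minimal distance between points of $S$. There is a diffeomorphism $h$, isotopic to the identity through maps sending $c$ to $c+sa_c$ for $s\in[0,1]$, such that $d_C(F,h_*F)=\max|a_c|$.
\end{cor}

\begin{proof}
The segments from $c$ to $c+a_c$ are disjoint. Let $h$ be the time-one flow of a compactly supported vector field of norm at most $\max|a_c|$ which equals $a_c$ along the segment issued from $c$. Theorem~\ref{T:KS} gives $d_C(F,h_*F)\leq\max|a_c|$. A matching of cost at most $\max|a_c|$ must send $c$ to $c+a_c$, so Theorem~\ref{T:complex} gives the reverse inequality.
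\end{proof}

\section{Applications}

\subsection{Examples: optimality of the estimates}

\emph{The exponent $1/2$.} Let $D$ be the unit disc and $P$ an inscribed regular $k$-gon. These sets are convex, so $d_C(\kk_D,\kk_P)$ is at most their Hausdorff distance, which is $O(k^{-2})$. Their masses are bounded. Let $g$ be the distance to the vertices of $P$, truncated at $1$, and let $d\vartheta$ be the length form of $\mathbb S^1$. Up to sign, $N(\kk_D)(g\,d\vartheta)$ is the integral of $g$ on the unit circle, which has order $k^{-1}$, whereas $N(\kk_P)(g\,d\vartheta)=0$. As $g$ is $1$-Lipschitz, the flat distance between the two cycles is at least a constant times $k^{-1}$. Taking products with a cube gives the same conclusion for every $n\geq2$.

\emph{The linear bound and the mass.} Let $F_k$ be the direct sum of the constant sheaves on the slabs $[0,1]^{n-1}\times[j/k,(j+1)/k)$, for $0\leq j<k$. Each slab is a closed box minus its top face, and the box lies within $1/k$ of this face. So the smoothing morphism $F_k\star\K_{1/k}\to F_k$ vanishes, and $d_C(F_k,0)\leq1/(2k)$. The mass $\M(F_k)$ has order $k$. On the other hand $N(F_k)=N(F_1)\neq0$, since $N$ depends only on the local Euler characteristic. The first bound of Theorem~\ref{T:main} is therefore attained up to a constant, and $\M(F)$ cannot be replaced by the mass of the current $N(F)$.

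\subsection{Stability of curvature measures}

For a compact subanalytic set $X\subset\R^n$, put $\M(X)=\M(\kk_X)$. If $X$ is a closed submanifold, this is the volume of its unit normal bundle. The Lipschitz--Killing curvature measures of $X$ are given by
\[
\mathcal C_j(X,g)=N(\kk_X)(g\,\varpi_j),\qquad0\leq j\leq n-1,
\]
where $g$ is a function on $\R^n$ and the $\varpi_j$ are fixed smooth translation-invariant forms \cite{Fu94}.

We say that $X$ and $Y$ are \emph{$\eps$-homotopy equivalent} if there are maps $a:X\to Y$ and $a':Y\to X$ that move points by at most $\eps$, and homotopies from $a'a$ and $aa'$ to the identities that keep each point within $2\eps$ of itself. A homeomorphism moving points by at most $\eps$ is an example.

\begin{cor}
If two compact subanalytic sets $X,Y\subset\R^n$ are $\eps$-homotopy equivalent, then for all $j$ and all smooth $g$,
\[
|\mathcal C_j(X,g)-\mathcal C_j(Y,g)|\leq C_n'\big(\M(X)+\M(Y)\big)\min\big\{\eps\|g\|_{C^3},\ \sqrt\eps\,\|g\|_{C^1}\big\}.
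\]
\end{cor}

\begin{proof}
The sheaf $\kk_Y\star\K_\eps$ is the direct image of the constant sheaf under the addition $Y\times B_\eps\to\R^n$. The map $x\mapsto(a(x),x-a(x))$ from $X$ to $Y\times B_\eps$ is a map over $\R^n$, so it induces a morphism $\kk_Y\star\K_\eps\to\kk_X$. The map $a'$ gives a morphism in the other direction. Their composite is induced by the map $x\mapsto(a'a(x),x-a'a(x))$ from $X$ to $X\times B_{2\eps}$. This map is homotopic over $\R^n$ to $x\mapsto(x,0)$, which induces the smoothing morphism. The same holds for $Y$. Hence $d_C(\kk_X,\kk_Y)\leq\eps$, and Theorem~\ref{T:main} applies.
\end{proof}

There is no assumption on the reach of the sets or on their normals, and the masses may tend to infinity. For instance, the curvature measures of polyhedra $X_k$ that are $\eps_k$-homotopy equivalent to $X$ converge as distributions to those of $X$ as soon as $\eps_k\to0$ and $\eps_k\M(X_k)\to0$.

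\subsection{Limits and noisy sheaves}

\begin{cor}
Let $(F_k)$ be a $d_C$-Cauchy sequence of constructible sheaves, with bounded masses and with supports in a fixed ball. Then $N(F_k)$ converges in flat norm to an integral Legendrian cycle. Two such sequences at distance tending to zero have the same limit.
\end{cor}

\begin{proof}
By Theorem~\ref{T:main} the currents form a Cauchy sequence in flat norm. The limit is integral by the closure theorem of Federer and Fleming \cite{FF}. It annihilates the multiples of $\alpha$ and $d\alpha$, since each $N(F_k)$ does. The last assertion again follows from Theorem~\ref{T:main}.
\end{proof}

The theorem also applies to observations of uncontrolled mass. Suppose that an unknown compactly supported constructible sheaf $F$ is observed through an arbitrary sheaf $G$ with $d_C(F,G)\leq\eps$. Let $F'$ be a compactly supported constructible sheaf within $\eps$ of $G$ whose mass is minimal up to a factor of two. Then $\M(F')\leq2\M(F)$, and so
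\[
\mathbf F\big(N(F')-N(F)\big)\leq3C_n\sqrt{2\eps}\;\M(F).
\]

\subsection{Exact Lagrangians}

Let $M$ be a closed connected oriented manifold of dimension $m\geq1$, and fix any Riemannian metric on $T^*M$. Lagrangians are taken closed, connected and exact. We write $\gamma$ for Viterbo's spectral distance with coefficients in $\kk$, which is bounded by the Hofer distance. We use two results.
\begin{itemize}
\item Each Lagrangian $L$ has a quantization $F_L$ on $M\times\R$. Its microsupport, away from the zero section, is the cone over a Legendrian lift of $L$, and its microlocal rank is one. It is zero for $z\ll0$ and constant of rank one for $z\gg0$. The projection $L\to M$ is a homotopy equivalence \cite{Gui}.
\item If $\gamma(L,L')<\eps$, then $F_L$ and a vertical translate of $F_{L'}$ are $(\infty,\eps)$-interleaved \cite{GV}.
\end{itemize}
We orient each Lagrangian so that its projection has degree one.

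\begin{thm}
For each compact set $A\subset T^*M$ there is a constant $C$ such that, for all Lagrangians $L$ and $L'$, with $\gamma=\gamma(L,L')$, and for all smooth $m$-forms $\varphi$ supported in $A$,
\[
\Big|\int_L\varphi-\int_{L'}\varphi\Big|\leq C\,(\Vol L+\Vol L')\min\Big\{\gamma\,\|\varphi\|_{C^3},\ \sqrt\gamma\,\big(\|\varphi\|_\infty+\|d\varphi\|_\infty\big)\Big\}.
\]
In particular the volume is lower semicontinuous for $\gamma$.
\end{thm}

\begin{proof}
Give $M$ an analytic structure. Closed Legendrians can be $C^1$-approximated by analytic ones \cite[Chapter 6]{CiE}, and both sides of the inequality are continuous under such approximations. We may thus assume that the two lifts are analytic. Then $F_L$ and $F_{L'}$ are constructible \cite[Theorem 8.4.2]{KS90}.

The cycle $N(F_L)$ has multiplicity $\pm1$ on a connected manifold, so it is the current of integration on the lift of $L$ for some orientation. Restriction to a generic line $\{y\}\times\R$ \cite[Section 9.4]{KS90} shows that its degree over $M$ is, up to a universal sign, the Euler characteristic of the stalk for $z\gg0$, which is $1$. So this orientation is the chosen one, up to a sign independent of $L$.

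Pull $\varphi$ back to $T^*M\times\R$. Cut it by a partition of unity subordinate to finitely many analytic charts $\R^m\subset M$, and by a $\Z$-invariant partition of unity in $z$. After a vertical translation, each piece is supported in a fixed cube $Q_R$, and Theorem~\ref{T:local} applies. The translates of $Q_{R'}$ have bounded overlap and project into a fixed compact subset of $T^*M$. Over that subset, the volume of a Legendrian lift is at most a constant times the volume of the Lagrangian. Summing gives the inequality.

Finally, let $\gamma(L_k,L)\to0$. To prove $\Vol L\leq\liminf\Vol L_k$ we may pass to a subsequence realizing the lower limit, and assume that the volumes are bounded. The inequality shows that $L_k$ converges weakly to $L$ as a current, and the mass of currents is weakly lower semicontinuous.
\end{proof}

\end{document}
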